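# Quantum periods and the quantum differential equation from arbitrary monotone spin Lagrangians

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tonkonog proved that the constant terms of the powers of the disc potential of a monotone Lagrangian torus are descendant Gromov–Witten invariants. We prove an identity for every monotone spin Lagrangian which gives his formula for all rationally essential Lagrangians, and in particular for all aspherical ones. We also lift the formula to a morphism of differential modules. Thus every oscillatory integral of the potential of any monotone torus is a linear combination of components of the $J$-function. As applications, monotone spin Lagrangians in Fano manifolds have zero simplicial volume, and the aspherical ones in $\mathbb{CP}^n$ are finitely covered by homotopy tori.

## 1. Introduction

### 1.1. Setting

Let $(X,\omega)$ be a closed connected symplectic $2n$-manifold. Let $L\subset X$ be a closed connected oriented spin Lagrangian. We assume that $L$ is monotone, meaning that on $\pi_2(X,L)$ the area is a positive multiple of the Maslov index. Put $\Gamma=\pi_1(L)$. Cohomology has complex coefficients.

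Fix a generic almost complex structure and a generic point $y$ of the universal cover $\tilde L$. For $h\in\Gamma$, let $n_h$ be the signed count of Maslov index 2 discs with a boundary marked point whose boundary lifts to a path from $y$ to $hy$. This is the degree of an evaluation map, and it is independent of both choices. Hence the *potential*
$$W=\sum_h n_h\,h\in\mathbb Z[\Gamma]$$
is central (compare [Da, EK]). For a torus it is the usual Laurent polynomial. Let $\tau:\mathbb C[\Gamma]\to\mathbb C$ be the coefficient of the identity.

Write $\langle\cdots\rangle_d$ for genus zero Gromov–Witten invariants summed over classes of Chern number $d$. Write $\alpha\star\beta=\sum_e t^e\,\alpha\star_e\beta$ for the quantum product. The $J$-function $\mathsf J$, without its prefactor $t^{c_1/\hbar}$, is defined by
$$\int_X\mathsf J\cup b=\int_Xb+\sum_{d\ge1,\ k\ge0}t^d\hbar^{-k-2}\langle\psi^kb\rangle_d .$$
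About descendants we use only the string, divisor and topological recursion equations. These determine $\mathsf J$ from $\star$ [CK, Ch. 10]. See [Hi] for descendants of general symplectic manifolds.

### 1.2. Previous results

Tonkonog [To, Theorem 1.1] proved that if $L$ is a **torus**, then
$$\tau(W^d)=d!\,\langle\psi^{d-2}\mathrm{pt}\rangle_d\qquad(d\ge2).\tag{1}$$
He also has a formula for certain Liouville subdomains, such as neighbourhoods of non-positively curved Lagrangians. It involves operations that he computes only for tori. The torus theorem, refined by curve classes, is still the form used by Diogo–Tonkonog–Vianna–Wu [DTVW]. Hong–Lin–Zhao [HLZ] give a bulk-deformed version for toric surfaces.

For the standard potential of a toric Fano manifold, Givental [Gi] relates all oscillatory integrals to the quantum differential equation. For general monotone tori, Smith [Sm] relates the ring $QH^*(X)$ to the Jacobian ring of $W$. Hugtenburg [Hu] proves that the cyclic open–closed map respects connections. His result is formal in $\hbar$ and assumes that all disc moduli spaces are smooth with submersive evaluation maps.

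On the topological side, aspherical monotone spin Lagrangians in $\mathbb{CP}^n$ have minimal Maslov number 2 [Fu, Da]. Evans–Kędra [EK] prove that the simplicial volume vanishes for monotone spin Lagrangians in $\mathbb C^n$ that are connected sums of odd-dimensional aspherical manifolds.

### 1.3. New results

Call $L$ *rationally essential* if $[L]$ has nonzero image in $H_n(B\Gamma;\mathbb Q)$. Examples are aspherical manifolds, and all manifolds with a map of nonzero degree to a closed aspherical manifold.

**Theorem A.** *For every $c\in H^*(L)$ pulled back from $B\Gamma$,*
$$\int_L\mathsf J\cup c=\tau\big(e^{tW/\hbar}\big)\int_Lc .$$
*In particular, if $L$ is rationally essential, then $\tau(W)=0$ and (1) holds.*

Formula (1) fails for $\mathbb{RP}^3\subset\mathbb{CP}^3$, where $W=0$, so essentiality cannot be omitted from the last sentence. The spin hypothesis cannot be omitted from the theorem either. For the graph of complex conjugation in $\mathbb{CP}^2\times\mathbb{CP}^2$ and $c=1$, the right side is zero, while the $t^3$ coefficient of the left side is $\pm12\hbar^{-5}$.

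Theorem A follows from a stronger statement. Let $N\subset\Gamma$ be a finitely generated normal subgroup that contains the support of $W$ and whose elements have finite conjugacy classes in $\Gamma$. The subgroup generated by the support always qualifies. For a torus we take $N=\Gamma$.

A homomorphism $\xi:N\to\mathbb C$ defines a derivation $\partial_\xi g=\xi(g)g$ of $\mathbb C[N]$. Let $\mathcal B$ be the quotient of $\mathbb C[N][t,\hbar]$ by the $\mathbb C[t,\hbar]$-span of the elements
$$F-\gamma F\gamma^{-1},\qquad \hbar\,\partial_\xi F+t\,(\partial_\xi W)F\qquad(F\in\mathbb C[N],\ \gamma\in\Gamma,\ \xi\in\operatorname{Hom}(N,\mathbb C)).$$
The operator $\nabla=\hbar t\partial_t+tW$ commutes with conjugation and with $\hbar\partial_\xi+t\,\partial_\xi W$, so it acts on $\mathcal B$. For a torus, $\mathcal B$ is the top twisted de Rham cohomology of $((\mathbb C^*)^n,W)$, and $\nabla$ is its Gauss–Manin connection.

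**Theorem B.** *For every $c\in H^*(L)$ pulled back from $B\Gamma$ there is a $\mathbb C[t,\hbar]$-linear map $\kappa:H^{\mathrm{ev}}(X)[t,\hbar]\to\mathcal B$ such that, for $\alpha\in H^{\mathrm{ev}}(X)$,*
$$\nabla\kappa(\alpha)=\kappa(c_1\star\alpha),\qquad\kappa(1)=\int_Lc,\qquad\kappa(\alpha)\equiv\int_L\alpha\cup c\pmod{t\mathcal B}.$$

The map $\kappa$ is polynomial in $t$ and $\hbar$, so its values can be integrated over non-compact cycles.

**Corollary C.** *Let $L$ be any monotone torus, and fix $\hbar\neq0$. Let $\Xi\subset(\mathbb C^*)^n$ be a semialgebraic $n$-cycle along which $e^{tW/\hbar}$ decays rapidly, locally uniformly for $t$ in a disc in $\mathbb C^*$. Then*
$$\int_\Xi e^{tW/\hbar}\,\frac{dx_1\cdots dx_n}{x_1\cdots x_n}$$
*is a linear combination of the components of $t^{c_1/\hbar}\mathsf J$, with coefficients independent of $t$.*

Tonkonog's theorem concerns the compact cycle $|x_1|=\dots=|x_n|=1$. The integral over that cycle does not determine the others. For example, $x+x^{-1}$ and $x+x^{-1}+y+y^2$ have the same constant terms but different spaces of oscillatory integrals.

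**Corollary D.** *Let $X$ be a smooth Fano variety with a Kähler form in the class $c_1$, and let $L$ be as in §1.1.*

1. *The simplicial volume of $L$ is zero. If $L$ is rationally essential, then $W\ne0$, so the minimal Maslov number is $2$.*
2. *Suppose $X$ is a complete intersection in projective space, for instance $\mathbb{CP}^n$. If $L$ is rationally essential, then $\Gamma$ contains $\mathbb Z^n$. If $L$ is aspherical, then it is finitely covered by a homotopy torus.*

For example, the product of a circle and a closed oriented surface of genus at least 2 has no monotone Lagrangian embedding in $\mathbb{CP}^3$, although it has one in $\mathbb C^3$ [EK].

In the proofs of Theorems A and B one may weight every curve by a character of $H_2(X,L;\mathbb Z)$ without any other change. This gives the versions refined by curve classes.

### 1.4. Method

We send a parametrised disc to the *centre of mass* of its lifted boundary loop. A boundary bubble occupies a set of measure zero in the circle. So the centre of mass sees only the position and the homotopy class of the bubble, and bubbles of Maslov index above 2 become negligible. A moduli space of discs with two interior constraints then yields the differential equation.

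Several ideas come from earlier work. Viewing discs as chains of loops is due to Fukaya [Fu]. Discs with two constrained interior points are used to compare connections by Ganatra–Perutz–Sheridan [GPS] and Hugtenburg [Hu], the latter building on Solomon–Tukachinsky. The operator $E$ in §3 is modelled on Getzler's connection [Ge]. Lemma 4.2 adapts an argument of Floer–Hofer–Salamon [FHS].

We use no virtual techniques for discs. The analytic inputs are the following standard facts.

- Gromov compactness, and generic transversality for simple curves and their evaluation maps [MS, BC]. Maslov index 2 discs on $L$ are simple [La].
- Simple three-pointed spheres form a pseudocycle that defines $\star$. The evaluation images of all other three-pointed stable maps are covered by strata of codimension at least 2 [MS, Ch. 6].
- Near a transversally cut out configuration with one node, gluing describes the compactified moduli space, compatibly with orientations [MS, Ch. 10; FOOO, Chs. 7–8; BC].

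## 2. The centre of mass

The centraliser of $N$ has finite index in $\Gamma$. So the centre of $N$ has finite index in $N$, and $[N,N]$ is finite by Schur's theorem. Hence the natural map
$$v:N\to\mathfrak t:=H_1(N;\mathbb R)$$
has finite kernel, and its image is a lattice. Put $T=\mathfrak t/v(N)$.

Let $I\subset\mathbb R[\Gamma]$ be the augmentation ideal. Let $I'$ be the span of the elements $(h-1)x$ with $h\in N$ and $x\in I$. The group $\Gamma$ acts by left multiplication on the affine space
$$\mathbb A=(1+I)/I' ,$$
and $h\in N$ acts as translation by $h-1$. The long exact sequence in $N$-homology of $0\to I\to\mathbb R[\Gamma]\to\mathbb R\to0$ shows that $v(h)\mapsto h-1$ embeds $\mathfrak t$ in $I/I'$. It also identifies $\mathbb A/\mathfrak t$ with the elements of augmentation 1 in $\mathbb R[\Gamma/N]$. For a torus, $\mathbb A=\mathbb R^n$.

Give $\mathbb A$ the direct limit topology of its finite-dimensional affine subspaces. Call a form smooth if it is smooth on each of them. Compact sets lie in such subspaces. Coordinate boxes form a basis of the topology and carry smooth bump functions.

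The action of $\Gamma$ is properly discontinuous. Indeed, for nonzero $x,y\in\mathbb R[\Gamma/N]$, all but finitely many translates of $x$ have support disjoint from that of $y$. The corresponding translates of a small $\ell^2$-ball about $x$ miss a small ball about $y$. The subgroup $N$ acts with finite kernel through a lattice of translations.

So $\mathbb A/\Gamma$ is Hausdorff, and is locally a finite quotient of a convex set. Invariant forms give a fine resolution of its constant sheaf. The same holds for
$$Y=(\mathbb A\times N^\natural)/\Gamma ,$$
where $N^\natural$ is the set of conjugacy classes of the group $N$, on which $\Gamma$ acts by conjugation. A *form on $Y$* means an invariant complex form on $\mathbb A\times N^\natural$.

Choose $\chi\in C_c^\infty(\tilde L)$ with $\sum_\gamma\chi(\gamma^{-1}x)=1$. Then $f(x)=\sum_\gamma\chi(\gamma^{-1}x)\,\gamma$ is a smooth equivariant map $\tilde L\to\mathbb A$.

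**Lemma 2.1.** *If $c\in H^k(L)$ is pulled back from $B\Gamma$, there is a closed $k$-form $\Theta$ on $\mathbb A$, invariant under $\Gamma$ and under translation by $\mathfrak t$, such that $f^*\Theta$ represents $c$.*

*Proof.* The space $\mathbb A$ is contractible and the stabilisers are finite. Hence invariant forms compute $H^*(B\Gamma)$, and $f$ induces the classifying map on cohomology. Choose an invariant representative and average it over the torus $T$, which acts on $\mathbb A/N$. The average is $\Gamma$-invariant because $\Gamma$ normalises $T$.

A finite index subgroup $\Gamma'\supset N$ commutes with $T$. So averaging does not change the class in $H^*(B\Gamma')$. The restriction $H^*(B\Gamma)\to H^*(B\Gamma')$ is injective, which finishes the proof. ∎

Let $u:(D,\partial D)\to(X,L)$ be a parametrised disc. Lift $s\mapsto u(e^{2\pi is})$ to $\ell:\mathbb R\to\tilde L$, so that $\ell(s+1)=g\,\ell(s)$ for some $g\in\Gamma$. If $g\in N$, define
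$$m(u)=(y,g)\in Y,\qquad y=\int_0^1f(\ell(s))\,ds .$$
This does not depend on the lift. For the rotated disc $u_\theta(z)=u(e^{2\pi i\theta}z)$,
$$m(u_\theta)=(y+\theta\,v(g),\,g).\tag{2}$$

The map $m$ extends continuously to Gromov limits. Along a convergent sequence, the lifted boundary paths stay in a compact set. Away from finitely many points they converge, on each arc, to a deck translate of the lifted boundary of the principal (parametrised) component. Dominated convergence gives the following.

**(★)** *The value of $m$ at a stable disc depends only on the principal component, the positions of the boundary bubbles, and countably many discrete data. The dependence is smooth on each stratum of positions.*

In particular, suppose $m(u)=(y,g)$ and a bubble with boundary class $h\in N$ is attached at $e^{2\pi is}$, with $0<s\le1$. The limiting path is $\ell$ on $[0,s)$ and $h\ell$ on $(s,1]$. The value of $m$ is therefore
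$$(y+(1-s)\,v(h),\ hg).\tag{3}$$

## 3. Chains

Our moduli spaces are non-compact, and we control them only up to codimension 2. This section sets up a complex in which they define chains.

### 3.1. Thin sets

A subset of $Y$ is *$j$-thin* if it is covered by the images of countably many smooth maps from manifolds of dimension at most $j$. Here a smooth map is one that lifts locally to a smooth map into a finite-dimensional subspace.

A compact $j$-thin set is locally a finite quotient of a compact subset of Euclidean space of Hausdorff dimension at most $j$. So it has covering dimension at most $j$, and its Čech cohomology vanishes above degree $j$.

For compact $A\subset Y$, let $\Omega^*(A)$ be the complex of forms on $Y$ modulo those vanishing near $A$. It computes the Čech cohomology of $A$. Let $C_*(A)$ be its algebraic dual. Let $C$ be the union of all $C_*(A)$, and let $F_jC$ be the union over $j$-thin $A$. Then $H_k(F_jC)=0$ for $k>j$. Define complexes $K\subset G\subset C$ and $P$ by
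$$G_k=\{x\in F_kC_k:\partial x\in F_{k-1}C\},\qquad K_k=F_{k-1}C_k+\partial F_kC_{k+1},\qquad P=G/K .$$

**Lemma 3.1.** *The complex $K$ is acyclic.*

*Proof.* Let $x+\partial x'\in K_k$ be a cycle, with $x\in F_{k-1}C_k$ and $x'\in F_kC_{k+1}$. Then $x$ is a cycle, so $x=\partial x''$ with $x''\in F_{k-1}C_{k+1}$. The primitive $x'+x''$ lies in $F_kC_{k+1}\subset K_{k+1}$. ∎

By definition,
$$P_k=\varinjlim H_k\big(C(A)/C(B)\big)=\varinjlim H^k_c(A\setminus B)^\vee ,$$
where the limit runs over compact pairs $B\subset A$ with $A$ $k$-thin and $B$ $(k-1)$-thin. So equalities in $P_k$ can be tested on forms that are closed near $A$ and vanish near $B$, for a sufficiently large such pair.

Let $m:M\to Y$ be a smooth map from an oriented $k$-manifold, with precompact image. Its *limit set* consists of the limits of $m(p_i)$ over sequences $p_i$ that leave every compact set. If the limit set is $(k-1)$-thin, then $\eta\mapsto\int_Mm^*\eta$ defines a class $[M]\in P_k$. The integrands have compact support.

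**Lemma 3.2.** *Suppose $M$ is the interior of a topological manifold with boundary $M^+$. Suppose $m$ extends continuously to $M^+$, is smooth on the smooth manifold $\partial M^+$, and has $(k-2)$-thin limit set on $M^+$. Then $\partial[M]=[\partial M^+]$.*

*Proof.* Let $B'$ be the limit set of $M^+$. Put $B=B'\cup m(\partial M^+)$ and $A=B\cup m(M)$. The map $M^+\setminus m^{-1}(B')\to A\setminus B'$ is proper and sends the boundary into $B\setminus B'$. The claim follows from naturality of the connecting map $H_c^{k-1}(B\setminus B')\to H^k_c(A\setminus B)$. ∎

### 3.2. Operators

For $a,b\in v(N)$, let $[a]$ be the loop $\theta\mapsto\theta a$ in $T$. Let $[a|b]$ be the image in $T$ of the triangle with vertices $0,a,a+b$. Regard these as currents, multiplied by the graded commutative Pontryagin product. For $a,a',b\in v(N)$,
$$\begin{gathered}\partial[a|b]=[a]+[b]-[a+b],\qquad [a][a|b]=[a+b][a|b]=0,\\ [a'][a+a']=[a'][a],\qquad[a'][a+a'|b]=[a'][a|b].\end{gathered}\tag{4}$$
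The two products in the first line are 3-chains in a plane, so they vanish. The second line follows by shifting the parameter of the circle $[a']$.

Chains in $T$ act on chains in $\mathbb A/N$. Abbreviate $[v(g)]$ to $[g]$, and similarly for triangles. For a smooth chain $x$ in $\mathbb A/N$ and $g\in N^\natural$, put
$$\begin{aligned}\Delta(x,g)&=([g]x,\ g),& S(x,g)&=\sum_hn_h\,([h]x,\ hg),\\ W(x,g)&=\sum_hn_h\,(x,\ hg),& E(x,g)&=\sum_hn_h\,([g|h]x,\ hg).\end{aligned}$$
These are well defined because each $W_a=\sum_{v(h)=a}n_hh$ is central in $\mathbb C[N]$. They are $\Gamma$-equivariant, and they are transposes of fibre integration operators on forms. They therefore act on $C$, and identities between them can be checked on smooth chains.

Each operator raises thinness by at most its degree, and so does its commutator with $\partial$. Hence all four preserve $G$ and $K$.

For each of the complexes $G,K,P$, a hat denotes the graded space of formal series $\sum t^i\hbar^jx_{ij}$, where $t^i\hbar^jx$ has degree $n-\dim x+2i+2j$. Define
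$$\mathbf d=\partial+tS+\hbar\Delta,\qquad\nabla'=\hbar t\partial_t+tW+\hbar tE .$$

**Lemma 3.3.** *We have $\mathbf d^2=0$ and $[\mathbf d,\nabla']=0$. The complexes $\hat K$ and $t\hat K$ are acyclic. In particular $H(\hat G,\mathbf d)\cong H(\hat P,\mathbf d)$.*

*Proof.* Each $[a]$ is a cycle, so $S$ and $\Delta$ anticommute with $\partial$. The $[a]$ anticommute and the $W_a$ commute, so $S^2=\Delta^2=0$. The operator $\Delta S+S\Delta$ has coefficients $[hg][h]+[h][g]$, which vanish by (4). Thus $\mathbf d^2=0$.

The operator $W$ commutes with $\partial$ and $S$. By (4), $E$ commutes with $S$ and $\Delta$. Hence
$$[\mathbf d,\nabla']=\hbar t\,\big(-S+[\Delta,W]+[\partial,E]\big).$$
The coefficients of the expression in parentheses are $-[h]+([hg]-[g])+([g]+[h]-[hg])=0$.

Acyclicity follows from Lemma 3.1 by solving order by order in $t$ and $\hbar$. ∎

Fix $\Theta$ as in Lemma 2.1. Let $\hat\Theta$ be the $\mathcal B$-valued form on $Y$ that equals $\Theta\cdot g$ on the component labelled $g$. Put $\lambda(x)=x(\hat\Theta)$ if $\dim x=\deg\Theta$, and $\lambda(x)=0$ otherwise. Extend this linearly in $t$ and $\hbar$ to $\lambda:\hat G\to\mathcal B$. All sums are finite, since a compact set involves finitely many labels and a homogeneous series has finitely many terms of each dimension.

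**Lemma 3.4.** *We have $\lambda\mathbf d=0$ and $\lambda\nabla'=\nabla\lambda$.*

*Proof.* Since $\Theta$ is closed, $\lambda\partial=0$. The relations defining $\mathcal B$ say that
$$\hbar\,v(g)\otimes g+t\sum_hn_h\,v(h)\otimes hg=0\quad\text{in }\mathfrak t\otimes\mathcal B.\tag{5}$$
Since $\Theta$ is $T$-invariant, integrating it along $[a]$ gives $\iota_a\Theta$, and integrating it along $[a|b]$ gives $\frac12\iota_b\iota_a\Theta$. So the transpose of $tS+\hbar\Delta$ sends $\hat\Theta$ to the contraction of $\Theta$ with (5), which is zero.

On the component $g$, the transpose of $tE$ sends $\hat\Theta$ to
$$\tfrac t2\sum_hn_h\,\iota_{v(h)}\iota_{v(g)}\Theta\cdot hg=-\tfrac\hbar2\,\iota_{v(g)}\iota_{v(g)}\Theta\cdot g=0,$$
again by (5). Finally, $\lambda$ commutes with $W$ and with $t\partial_t$. ∎

Lemmas 3.3 and 3.4 give a $\mathbb C[t,\hbar]$-linear map
$$\lambda:H(\hat P,\mathbf d)\to\mathcal B\qquad\text{with}\qquad\lambda\nabla'=\nabla\lambda.\tag{6}$$

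## 4. Moduli spaces

### 4.1. Interior constraints

Choose a compatible almost complex structure $J_0$ for which the spaces of simple genus zero stable maps are regular, with evaluation at each marked point transverse to $L$.

The orientation of $L$ gives a nowhere zero section of $\det_{\mathbb C}TX$ along $L$. Extend it generically over $X$. Its zero set $\Sigma$ is a cooriented submanifold that is disjoint from $L$ and dual to $c_1$. A disc of Maslov index $2d$ has intersection number $d$ with $\Sigma$.

Next choose generic smooth maps from closed oriented manifolds to $X$ that represent a basis of $H_{\mathrm{ev}}(X;\mathbb Q)$, including the identity of $X$. Call them *basic cycles*.

For a basic cycle $Z$ dual to $\alpha$, put $Z_0=Z\times_X\Sigma$. For $e\ge1$, let $Z_e$ be the space of simple three-pointed $J_0$-spheres of Chern number $e$ with one point on $Z$ and one on $\Sigma$. Map it to $X$ by the remaining point. Then $Z_e$ is a pseudocycle of dimension $\dim Z+2e-2$, dual to $c_1\star_e\alpha$.

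Now let $Z$ be any pseudocycle or bordism of pseudocycles. Let $R_0(Z)$ be its limit set. For $e\ge1$, let $R_e(Z)$ consist of the closure of its image, together with all points joined to that closure by a connected union of $J_0$-spheres of total Chern number at most $e$. Call $Z$ *admissible* if:

- $Z$ and $\partial Z$ are transverse to $L$;
- each $R_e(Z)$, $e\ge0$, is covered by countably many smooth maps that are transverse to $L$ and whose domains have dimension at most $\dim Z+2e-2$.

**Lemma 4.1.** *Basic cycles $Z$ and the associated $Z_e$ are admissible. Homologous admissible pseudocycles are joined by finitely many admissible bordisms with admissible ends.*

*Proof.* Two distinct points on a connected union of spheres are joined by a chain of distinct simple spheres. Chains with $l\ge1$ components, total Chern number $e$, and a marked point at each end form a manifold of dimension $2n+2e-2l$. Constraining one end to a generic $Z$ leaves dimension $\dim Z+2e-2l$. This proves the claim for basic cycles and for $Z_0$.

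For $e,e'\ge1$, a point of $R_{e'}(Z_e)$ either lies on $Z$ or is joined to $Z$ by such a chain of Chern number at most $e+e'$. If the chain has one component, its Chern number is at most $e+e'-1$. In every case the dimension is at most
$$\dim Z+2(e+e')-4=\dim Z_e+2e'-2 .$$
We cover $R_0(Z_e)$ by the strata of codimension at least 2 that account for all the other constrained three-pointed stable maps.

Homologous pseudocycles $Z',Z''$ are joined by a bordism $V$ [Zi]. Take a generic isotopy $\phi_s$ of $X$ with $\phi_0=\mathrm{id}$. By the same count of chains, $\phi_1V$, its ends, and the tracks of $Z'$ and $Z''$ under the isotopy are admissible. ∎

For each basic $Z$ and each $e$, fix such bordisms between a positive multiple of $Z_e$ and an integer combination of basic cycles. From now on, a *constraint* means one of these countably many pseudocycles and bordisms. Fix their covering maps as well.

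### 4.2. Rotation-invariant transversality

Choose a generic $J_1$. Then choose a generic path $J_r$ of compatible structures, equal to $J_0$ for $r\le\frac13$ and to $J_1$ for $r\ge\frac23$. We consider parametrised discs satisfying
$$du(z)\circ j=J_{|z|}(u(z))\circ du(z),\qquad u(\partial D)\subset L.\tag{7}$$
This equation is invariant under rotation. Call a solution *primitive* if no nontrivial rotation fixes it. Any other nonconstant solution has the form $w(z^p)$ with $p\ge2$, where $w$ is primitive for the path $J_{r^{1/p}}$. What follows applies to all of these paths simultaneously.

**Lemma 4.2.** *For primitive $u$, an open dense set of interior points $z\ne0$ satisfies $du(z)\neq0$ and $u(z')\ne u(z)$ for all $z'\ne z$ with $|z'|=|z|$.*

*Proof.* Openness follows from local injectivity of immersions and compactness of circles. The angular derivative of $u$ solves the linearised equation and is not identically zero. By the similarity principle, the zeros of $du$ in the punctured open disc are isolated.

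Suppose some open set contains no point of the stated kind. Shrink it so that the circles centred at $0$ that meet it contain no zero of $du$. Apply Baire's theorem to a countable family of pairs of disjoint small closed discs on which $u$ is an embedding. This gives a smaller open set and a smooth map $\varphi$ on it with
$$u\circ\varphi=u,\qquad|\varphi(z)|=|z|,\qquad\varphi(z)\ne z .$$
Equation (7) uses the same almost complex structure at $z$ and $\varphi(z)$, so $\varphi$ is holomorphic. Since $|\varphi(z)/z|=1$, it is a nontrivial rotation. By unique continuation this rotation fixes $u$, a contradiction. ∎

At such a point $z$, a variation of the path supported near $(|z|,u(z))$ affects the equation only near $z$. The usual argument [MS, §§3.2, 3.4] now applies. The universal space of primitive solutions is a manifold, and evaluation at any finite set of distinct points is a submersion. By density, one can use variations that avoid any given radius.

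So the primitive solutions of Maslov index $2d$ form a manifold of dimension $n+2d$. We may also assume that the following conditions, and the combinations of them used below, are cut out transversally.

- The point $u(0)$ lies on a constraint, on its boundary, or on one of the covering maps.
- For some $r\in(0,1)$, the point $u(r)$ lies on $\Sigma$, or on a $J_r$-sphere of Chern number 1. The latter is only ever combined with the condition that $u(0)$ lies on a basic cycle.
- For $\zeta=1$, or for a varying $\zeta\in\partial D$, the point $u(\zeta)$ lies on a $J_1$-sphere of Chern number 1 or on the boundary of a $J_1$-disc of Maslov index 2. This disc may carry an interior point constrained to $\Sigma$.

Constant discs are regular. For them these conditions are transverse by §4.1 and by the genericity of $J_1$ and of the path.

Let $\mathcal M_0=L$. For $d\ge1$, let $\mathcal M_d$ be the space of primitive solutions of Maslov index $2d$ with boundary class in $N$. Define
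$$\mathcal M_d(Z)=\mathcal M_d\times_XZ,\qquad\mathcal H_d(Z)=\{(r,u)\in(0,1)\times\mathcal M_d(Z):u(r)\in\Sigma\},$$
where the fibre product uses $u(0)$. We use $\mathcal H_d(Z)$ only for basic $Z$. The dimensions are $k=n+2d-\operatorname{codim}Z$ and $k-1$ respectively. Both spaces map to $Y$ by $m$.

### 4.3. Degenerations

We call the following limit configurations *faces*. In each, the principal component is primitive or constant, and there is no further degeneration.

- **(a)** For either space, one disc of Maslov index 2 is attached at a point $\zeta\ne1$ of $\partial D$.
- **(b)** For $\mathcal H_d(Z)$, the parameter $r$ tends to $1$. One disc of Maslov index 2 is attached at $1$ and carries the point on $\Sigma$.
- **(c)** For $\mathcal H_d(Z)$, the parameter $r$ tends to $0$, and the limit lies in $\mathcal M_{d-e}(Z_e)$ for some $e\ge0$.

For a bordism $Z$ there is also the face $\mathcal M_d(\partial Z)$.

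**Lemma 4.3.** *After adding its faces, each of $\mathcal M_d(Z)$ and $\mathcal H_d(Z)$ satisfies the hypotheses of Lemma 3.2.*

*Proof.* The faces are transversally cut out and have one real gluing parameter. In (c) this parameter is $r$, and for $e=0$ no gluing is needed. Nearby solutions are primitive: otherwise the limit would have a nontrivial rotational symmetry, which a single boundary bubble, a primitive principal component and a simple sphere each exclude. So adding the faces gives a topological manifold with boundary, and $m$ extends to it by §2.

It remains to bound the limit set. For an arbitrary Gromov limit, use the following notation.

- There are bubble trees at $b$ boundary points, of total Maslov index $2d'\ge2b$.
- The trees at interior points other than $0$ have total Chern number $e'$.
- The tree at $0$ has Chern number $e\ge0$.
- We put $\epsilon=1$ if $e>0$ or if the points of $Z$ diverge, so that $u(0)\in R_e(Z)$. Otherwise $\epsilon=0$.
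- We put $\epsilon'=1$ if the principal component $u$ is neither constant nor primitive. Otherwise $\epsilon'=0$.

The component $u$ has Maslov index $2(d-d'-e-e')$. If $\epsilon'=1$, passing to the underlying primitive disc lowers this by at least 2. If $\epsilon=1$, admissibility replaces the constraint by one of dimension at most $\dim Z+2e-2$. By (★), the values of $m$ on these limits form a $(k-\delta)$-thin set, where
$$\delta=(2d'-b)+2(e'+\epsilon+\epsilon').$$

*The space $\mathcal M_d(Z)$.* We need a $(k-2)$-thin limit set, so only $\delta=1$ needs attention. Then there is one boundary tree, of Maslov index 2. If it contains a sphere, then $u(\zeta)$ lies on a sphere of Chern number 1, which costs two more dimensions. If $\zeta=1$, or if the constraint lies in $\partial Z$, one more dimension is lost. What remains is face (a).

*The space $\mathcal H_d(Z)$.* We need a $(k-3)$-thin limit set, so we may assume $\delta\le2$. Let $r_\infty$ be the limit of $r$.

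Suppose $0<r_\infty<1$. Either $u(r_\infty)\in\Sigma$, or $\delta=2$ and $u(r_\infty)$ lies on a $J_{r_\infty}$-sphere of Chern number 1. Each condition has codimension 2 and involves one new parameter, so the bound improves to $k-\delta-1$. The case $\delta=0$ is $\mathcal H_d(Z)$ itself. The case $\delta=1$ reduces to face (a) as above.

Suppose $r_\infty=1$. Since $\Sigma\cap L=\emptyset$, there is a nonconstant tree at $1$. Its position is fixed, so the bound is $k-\delta-1$ with $\delta\ge1$. For $\delta=1$ we obtain face (b), unless the tree contains a sphere, which again costs two dimensions.

Suppose $r_\infty=0$. The tree at $0$ is a three-pointed stable map through $u(0)$, $Z$ and $\Sigma$. If $e=0$, then $u(0)$ lies on $Z_0$. The bound becomes $k-\delta-2$, and $\delta=0$ is face (c). If $e>0$, then $\delta=2$ and there is no other degeneration. Either the tree is a simple sphere, which gives face (c), or $u(0)$ lies on a stratum of dimension at most $\dim Z_e-2$, which gives the bound $k-4$. ∎

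### 4.4. Boundary formulas

The spin structure orients spaces of parametrised discs [FOOO, §8.1]. Their virtual dimensions relative to $L$ are even. Gluing at a boundary or interior node preserves the fibre product orientation of parametrised maps.

Orient $\operatorname{Aut}(D,1)$ by the identification $\varphi\mapsto\varphi^{-1}(0)$ with the open disc. This fixes the signs in $W$ in the usual way: the unit circle in $\mathbb C$, with its invariant framing, has $W=x$. Boundaries are oriented with the outward normal first.

**Proposition 4.4.** *The following hold in $P$. For a pseudocycle constraint $Z$,*
$$\partial[\mathcal M_d(Z)]=-S[\mathcal M_{d-1}(Z)],\qquad\Delta[\mathcal M_d(Z)]=0,\qquad E[\mathcal M_d(Z)]=0.\tag{8}$$
*For a bordism, the same holds with the extra term $(-1)^n[\mathcal M_d(\partial Z)]$ in the first formula. For a basic cycle $Z$,*
$$\partial[\mathcal H_d(Z)]=-S[\mathcal H_{d-1}(Z)]+W[\mathcal M_{d-1}(Z)]-\sum_{e=0}^d[\mathcal M_{d-e}(Z_e)],\tag{9}$$
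$$\Delta[\mathcal H_d(Z)]=d\,[\mathcal M_d(Z)].\tag{10}$$

*Proof.* By Lemmas 3.2 and 4.3, each boundary is the sum of the faces.

*Face (a).* Glue in a disc of Maslov index 2 that counts with sign $\sigma$ in $W$. Its two reparametrisation parameters become the position $a\in D$ of its centre. In half-plane coordinates the reparametrisation is $z\mapsto(z-\operatorname{Re}a)/\operatorname{Im}a$, so our convention gives $a$ the complex orientation. Near the face, $\mathcal M_d(Z)$ is thus oriented as $\sigma$ times the product of $\{a\in D\}$ with the space of principal components.

The face is therefore oriented as $\sigma$ times the space of pairs $(s,u)$, where $\zeta=e^{2\pi is}$. The same holds for $\mathcal H_d(Z)$, since moving the two-dimensional factor $\{a\in D\}$ past $r$ introduces no sign.

By (★), on this face $m$ depends only on $(s,u)$ and the class $h$ of the bubble. For almost every $(s,u)$, the signed count of bubbles of class $h$ is $n_h$. By the area formula, the integral of a test form over the face is the sum over $h$ of $n_h$ times its integral over the pairs $(s,u)$.

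Terms with $h\notin N$ vanish because $n_h=0$. For $h\in N$, the class of $u$ also lies in $N$, and by (3) the parameter $s$ traverses $-[h]$. This gives the terms $-S[\,\cdot\,]$ in (8) and (9).

*Face (b).* Place the centre of the bubble at its marked intersection with $\Sigma$. The condition $u(r)\in\Sigma$ then reads $r-a=0$, and $a\mapsto r-a$ preserves orientation. So near this face, $\mathcal H_d(Z)$ is oriented as $(0,1)\times\mathcal M_{d-1}(Z)$, multiplied by $\sigma$ and by the local intersection sign. Each bubble has total intersection number 1 with $\Sigma$. By (3) with $s=1$, the contribution is $W[\mathcal M_{d-1}(Z)]$.

*Face (c).* The collar is $(0,\varepsilon)\times\mathcal M_{d-e}(Z_e)$ with the product orientation. The end $r=0$ contributes $-[\mathcal M_{d-e}(Z_e)]$. This proves (9) and the first formula in (8).

*The rest of (8).* The space $\mathcal M_d(Z)$ is rotation invariant. By (2), the closure $A$ of its image is invariant under $(y,g)\mapsto(y+\theta v(g),g)$. Represent $[\mathcal M_d(Z)]$ by $x\in C_k(A)$. Then $\Delta x$ is carried by $A$, so it lies in $F_kC_{k+1}\subset K$. The chain $Ex$ is carried by the points $(y+s\,v(h),hg)$ with $(y,g)\in A$, $s\in[0,1]$ and $n_h\neq0$. So it lies in $F_{k+1}C_{k+2}\subset K$.

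*Formula (10).* By (2), $\Delta[\mathcal H_d(Z)]$ is represented by $(\theta,r,u)\mapsto m(u_\theta)$. Setting $z=re^{-2\pi i\theta}$ and $u'=u_\theta$ identifies the domain with
$$\{(z,u'):0<|z|<1,\ u'\in\mathcal M_d(Z),\ u'(z)\in\Sigma\}.$$
The order $(\theta,r)$ gives $z$ the complex orientation. Almost every $u'$ is transverse to $\Sigma$ and has $u'(0)\notin\Sigma$. For such $u'$ the signed number of points $z$ is $d$. The area formula gives (10). ∎

## 5. Proofs of Theorems A and B and Corollary C

**Proof of Theorem B.** By linearity we may assume that $c$ is homogeneous, of degree at most $n$. Choose $\Theta$ by Lemma 2.1. In $\hat P$ put
$$\mathbf M(Z)=\sum_dt^d[\mathcal M_d(Z)],\qquad\mathbf H(Z)=\sum_dt^d[\mathcal H_d(Z)].$$
By (8), $\mathbf M(Z)$ is a $\mathbf d$-cycle of degree $\operatorname{codim}Z$ when $Z$ is a pseudocycle. For a bordism, $\mathbf d\,\mathbf M(Z)=(-1)^n\mathbf M(\partial Z)$.

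For a basic cycle $Z$ dual to $\alpha$, define $\kappa(\alpha)=\lambda(\mathbf M(Z))$ using (6), and extend linearly. The bordisms fixed in §4.1 give $\lambda(\mathbf M(Z_e))=\kappa(c_1\star_e\alpha)$. Formulas (8)–(10) give
$$\mathbf d\,\mathbf H(Z)=\nabla'\mathbf M(Z)-\sum_et^e\,\mathbf M(Z_e).$$
Apply $\lambda$. The terms with $2e>\operatorname{codim}Z$ may be ignored, because their sum is a power of $t$ times a cycle of negative degree, and $\lambda$ vanishes in negative degrees. We obtain $\nabla\kappa(\alpha)=\kappa(c_1\star\alpha)$.

For the normalisations, lift $\mathbf M(Z)$ to $x\in\hat G$ so that its $t^0$ coefficient is integration over the closed manifold $\mathcal M_0(Z)=L\times_XZ$. This coefficient is killed by $\partial$. It is also killed by $\Delta$, since its label is $g=1$. Hence $\mathbf dx\in t\hat K$. By Lemma 3.3 we can correct $x$ by an element of $t\hat K$ to obtain a cycle. Therefore
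$$\kappa(\alpha)\equiv\int_{L\times_XZ}f^*\Theta=\int_L\alpha\cup c\pmod{t\mathcal B}.$$
For $\alpha=1$, the coefficient of $t^i\hbar^j$ has dimension $n+2i+2j$. Since $\deg\Theta\le n$, only $i=j=0$ can contribute. So $\kappa(1)=\int_Lc$ exactly. ∎

**Proof of Theorem A.** We may assume that $c$ is homogeneous with $\deg c\equiv n\pmod2$, since in the other parity both sides vanish.

The element $W$ is central and $\tau\circ\partial_\xi=0$. So $F\mapsto\tau(Fe^{tW/\hbar})$ is a well-defined map $\mathcal B\to\mathbb C[\hbar^{\pm1}][[t]]$, and it takes $\nabla$ to $\hbar t\partial_t$. By Theorem B, $\Phi(\alpha)=\tau(\kappa(\alpha)e^{tW/\hbar})$ satisfies
$$\hbar t\partial_t\Phi(\alpha)=\Phi(c_1\star\alpha),\qquad\Phi(\alpha)|_{t=0}=\int_L\alpha\cup c.\tag{11}$$
These conditions determine $\Phi=\sum t^d\Phi_d$. Indeed, they give
$$\Phi_d\big((d\hbar-c_1)\cup\alpha\big)=\sum_{e\ge1}\Phi_{d-e}(c_1\star_e\alpha),$$
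and $d\hbar-c_1$ is invertible for $d\ge1$.

Let $b\in H^{\mathrm{ev}}(X)$ be the pushforward of $c$, and put
$$\Psi(\alpha)=\int_X\alpha\cup b+\sum_{d\ge1,\ k\ge0}t^d\hbar^{-k-1}\langle\alpha,\psi^kb\rangle_d .$$
Since $c_1|_L=0$, we have $c_1\cup b=0$. The divisor equation therefore gives
$$\hbar t\partial_t\Psi(\alpha)=\sum_{d\ge1,\ k\ge0}t^d\hbar^{-k}\langle c_1,\alpha,\psi^kb\rangle_d .$$
The terms with $k=0$ sum to $\int_X(c_1\star\alpha)\cup b$. By topological recursion, the others sum to $\sum_{d,k\ge1}t^d\hbar^{-k}\langle c_1\star\alpha,\psi^{k-1}b\rangle_d$. So $\Psi$ also satisfies (11), and $\Phi=\Psi$.

Now set $\alpha=1$. The string equation gives $\Psi(1)=\int_X\mathsf J\cup b=\int_L\mathsf J\cup c$, while $\Phi(1)=\tau(e^{tW/\hbar})\int_Lc$.

If $L$ is rationally essential, we can choose $c$ of degree $n$ with $\int_Lc=1$. Then $b=\mathrm{pt}$, and comparing coefficients gives $\tau(W)=0$ and (1). ∎

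**Proof of Corollary C.** Take $N=\Gamma$ and $c$ of degree $n$ with $\int_Lc=1$. By Stokes' theorem,
$$F\longmapsto\int_\Xi F\,e^{tW/\hbar}\,\frac{dx_1\cdots dx_n}{x_1\cdots x_n}$$
is well defined on $\mathcal B$. It takes $\nabla$ to $\hbar t\partial_t$. Composing it with $\kappa$ gives a solution $\Phi_\Xi$ of the differential equation in (11), and $\Phi_\Xi(1)$ is the integral in the statement. By Givental's fundamental solution [CK, §§10.2–10.3], every solution, evaluated on the class $1$, has the form $\int_Xb\cup t^{c_1/\hbar}\mathsf J$ with $b$ independent of $t$. ∎

## 6. Proof of Corollary D

We use the agreement of algebraic and symplectic Gromov–Witten invariants, due to Li–Tian and Siebert. The next lemma is a standard consequence of Mori theory [Ko].

**Lemma 6.1.** *If $X$ is Fano, then $\langle\psi^{d-2}\mathrm{pt}\rangle_d>0$ for some $d\ge2$.*

*Proof.* There are rational curves through a very general point $x$, and all of them are free. Let $d\ge2$ be their minimal anticanonical degree. By minimality, a one-pointed stable map of degree $d$ that sends the marked point to $x$ is irreducible and birational onto its image. These maps therefore form a nonempty smooth projective scheme $F$ of the expected dimension $d-2$. The invariant equals $\int_F\psi^{d-2}$.

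The universal curve $U\to F$ is a $\mathbb P^1$-bundle. It has a section $\sigma$ with normal class $-\psi$, which is contracted by $\mathrm{ev}:U\to X$. Hence $\mathrm{ev}^*c_1=d(\sigma+\psi)$ and $\sigma(\sigma+\psi)=0$, so
$$\int_U(\mathrm{ev}^*c_1)^{d-1}=d^{\,d-1}\int_F\psi^{d-2}.$$
By bend-and-break and minimality, $\mathrm{ev}$ has finite fibres over $X\setminus\{x\}$. Since $c_1$ is ample, the left side is positive. ∎

**Proof of part 1.** If $L$ is not rationally essential, its simplicial volume vanishes by Gromov's mapping theorem [Gr].

If $L$ is rationally essential, Theorem A and Lemma 6.1 give $W\ne0$ and $n_1=0$. So $n_h\ne0$ for some $h\ne1$. We conclude as in [EK]. Consider the Maslov index 2 discs with a boundary marked point and with boundary in the conjugacy class of $h$. Since $h\ne1$, they cannot degenerate to spheres, so they form a closed oriented $n$-manifold. It is a circle bundle, and hence has zero simplicial volume. Its evaluation map to $L$ has degree $n_h$ times the size of the conjugacy class. This degree is nonzero, so the simplicial volume of $L$ vanishes. ∎

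**Proof of part 2.** We may assume $n\ge2$. Let $X\subset\mathbb{CP}^{n+l}$ have degrees $d_1,\dots,d_l$, and put $d_0=n+l+1-\sum_{j\ge1}d_j$. By Givental's theorem [Gi; CCGK, §D], there is a constant $a$ with
$$1+\sum_{d\ge2}\langle\psi^{d-2}\mathrm{pt}\rangle_d\,t^d=e^{-at}\sum_{k\ge0}\frac{\prod_{j=1}^l(d_jk)!}{(k!)^{n+l+1}}\,t^{d_0k}.$$
If $L$ is rationally essential, Theorem A gives
$$\Pi(s):=\sum_{d\ge0}\tau\big((W+a)^d\big)s^d=\sum_{k\ge0}\frac{\prod_{j=0}^l(d_jk)!}{(k!)^{n+l+1}}\,s^{d_0k}.$$

The right side is a hypergeometric series ${}_nF_{n-1}$ in a constant multiple of $s^{d_0}$. Its upper parameters are the fractions $i/d_j$ with $0<i<d_j$, and its lower parameters all equal 1. The hypergeometric local system is therefore irreducible, and its monodromy at $0$ is a single unipotent Jordan block of size $n$ [BH].

Let $\mathbb V$ be its pullback to the $s$-line. By Clifford's theorem $\mathbb V$ is semisimple. Its monodromy at $0$ is still a single Jordan block, so $\mathbb V$ is irreducible. It is spanned by the branches of $\Pi$.

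Now choose a central subgroup $\Lambda\cong\mathbb Z^\rho$ of finite index in $N$. Let $Q(x)$ be the matrix of multiplication by $W+a$ on the free $\mathbb C[\Lambda]$-module $\mathbb C[N]$. Multiplication by $g\in N$ has trace $[N:\Lambda]\,g$ if $g\in\Lambda$, and trace $0$ otherwise. So for small $s$,
$$\Pi(s)=\frac1{[N:\Lambda](2\pi i)^\rho}\int_{|x_1|=\dots=|x_\rho|=1}\operatorname{tr}\big((1-sQ(x))^{-1}\big)\,\frac{dx_1\cdots dx_\rho}{x_1\cdots x_\rho}.$$
Since $\Pi$ is not rational, $\rho\ge1$.

Let $H_s\subset(\mathbb C^*)^\rho$ be the hypersurface $\det(1-sQ)=0$, and let $U_s$ be its complement. Over a Zariski open set of values of $s$, the integral shows that $\mathbb V$ is a subquotient of the local system $H_\rho(U_s)\cong H^\rho_c(U_s)$. In the exact sequence
$$H_c^{\rho-1}(H_s)\to H_c^\rho(U_s)\to H^\rho_c((\mathbb C^*)^\rho)$$
the last term is constant. Since $\mathbb V$ is irreducible of rank at least 2, it is a subquotient of a weight-graded piece of $H_c^{\rho-1}(H_s)$.

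After shrinking the base, each such piece is a polarisable variation of Hodge structure whose types $(p,q)$ satisfy $0\le p\le\rho-1$ [De]. By the monodromy theorem [Sc, Theorem 6.1], its local monodromies have Jordan blocks of size at most $\rho$. Hence $\rho\ge n$, and $\Gamma$ contains $\mathbb Z^n$.

If $L$ is aspherical, the cover corresponding to $\mathbb Z^n$ is an $n$-manifold homotopy equivalent to $T^n$. Its top homology is nonzero, so it is closed and the cover is finite. ∎
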